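# Alexandrov embedded constant mean curvature tori in Berger spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Berger spheres $\mathbb S^3_\tau$, $0<\tau<1$, connect the round sphere to the collapsed geometry $\mathbb S^2\times\mathbb R$. We show that every embedded minimal or constant mean curvature torus in $\mathbb S^3_\tau$ has spectral genus at most two. More precisely, the Alexandrov embedded tori are exactly the closed members of a two-parameter family of unduloids issuing from the Hopf cylinder. We describe the surfaces by the sinh-Gordon equation with one Sym point inside the unit disc, and we maximize a flux by deforming spectral data. Compactness comes from a curvature estimate for Alexandrov embedded cylinders.

## 1. Introduction

On the unit sphere of $\mathbb C^2$ put $\eta=\det(X,dX)$ and $\theta=\operatorname{Im}(\bar X^tdX)$. The Berger sphere $\mathbb S^3_\tau$ carries the metric $|\eta|^2+\tau^2\theta^2$. It fibres over the sphere of curvature $4$ with bundle curvature $\tau$. **Throughout, $0<\tau<1$**, so the sectional curvature is positive.

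For each $H\ge0$ the preimage of a circle of geodesic curvature $2H$ is an embedded torus of constant mean curvature (CMC) $H$, the Hopf torus. There are others. Torralbo [20] found rotational embedded minimal tori that are not Hopf tori, and Liu and Ma [16] study embedded CMC tori in hemispheres.

Classification theorems are known at the two ends of the family. For $\tau=1$, Brendle [6] proved the Lawson conjecture, and Andrews and Li [4] proved the Pinkall–Sterling conjecture that embedded CMC tori are rotational. Hauswirth, Kilian and Schmidt treated Alexandrov embedded tori [13]. As $\tau\to0$ the local geometry tends to $\mathbb S^2\times\mathbb R$. There the same authors proved that properly embedded minimal annuli belong to the Abresch family, which has spectral genus at most two [12]. Manzano and Torralbo [17] found embedded CMC tori in $\mathbb S^2\times\mathbb R$ without continuous symmetry. We know of no classification in the literature for any $0<\tau<1$, even for $H=0$.

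**Definition 1.1.** Let $X:\Sigma\to\mathbb S^3_\tau$ have mean curvature $H\ge0$ with respect to the normal $N$. A *filling* of $X$ is a complete connected Riemannian manifold $W$ with boundary $\Sigma$, together with a local isometry $W\to\mathbb S^3_\tau$ extending $X$ for which $N$ points inwards. A torus is *Alexandrov embedded* if it has a compact filling.

Every embedded CMC torus is Alexandrov embedded.

**Main Theorem.** *Let $0<\tau<1$ and $H\ge0$. An Alexandrov embedded torus of constant mean curvature $H$ in $\mathbb S^3_\tau$ has spectral genus at most two. A CMC torus is Alexandrov embedded if and only if, for one of its periods, its spectral datum is that of an unduloid.*

The unduloids are introduced in Definition 2.7. They have two parameters for each $(\tau,H)$, and genus two does occur among them (Remark 8.1). An unduloid covers a torus when a second period satisfies the closing conditions. We do not enumerate these tori, or decide which of them are embedded.

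The plan of maximizing a flux by Whitham deformations, and the local-to-global treatment of fillings, come from [12, 13, 14]. Integrability of the Lorentzian sigma model on Berger spheres is known in physics [7, 9, 15], and formula (2.2) below is modelled on that theory and on Bobenko's formula [5].

The geometric estimates of Meeks and Rosenberg used in [12] are not available here, and we prove a substitute. We also carry the unimodular double points of the spectral curve along the deformation. They can then be counted on the Hopf cylinder, and no analysis of the genus two surfaces is needed.

## 2. Proof of the Main Theorem

We state the result of each later section and then assemble the proof.

**Section 3. The Sym formula.** There is a unique $s=re^{i\varphi}$ with $0<r<1$ and $0<\varphi\le\pi/2$ such that
$$c:=H+i\tau=\frac{2s}{|1-s^2|}.$$
Put $\lambda_*=s^2$ and $\beta=\frac{1-r^2}{1+r^2}\cot\varphi$. For $\omega:\mathbb C\to\mathbb R$ let
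$$\Omega_\lambda=\frac14\begin{pmatrix}2\omega_z&i\lambda^{-1}e^{\omega}\\ ie^{-\omega}&-2\omega_z\end{pmatrix}dz+\frac14\begin{pmatrix}-2\omega_{\bar z}&ie^{-\omega}\\ i\lambda e^{\omega}&2\omega_{\bar z}\end{pmatrix}d\bar z .$$
The equation $dF_\lambda=F_\lambda\Omega_\lambda$, $F_\lambda(0)=1$, is solvable exactly when
$$\Delta\omega+\sinh\omega\cosh\omega=0. \tag{2.1}$$

**Proposition 2.1.** *Let $\omega$ solve (2.1), let $v\in\mathbb C^2\setminus\{0\}$, and put $\psi=F_{\lambda_*}^{-1}v$. Then*
$$X=|\Psi|^{-1-i\beta}\,\Psi,\qquad \Psi=F_1\psi, \tag{2.2}$$
*is a conformal immersion into $\mathbb S^3_\tau$ with mean curvature $H$. Its metric is uniformly equivalent to $e^{2\omega}|dz|^2$, and $\log|\Psi|$ has bounded gradient in this metric. Up to isometry every CMC torus arises in this way, with $\omega$ and the line $[\psi]$ doubly periodic.*

**Section 4. Spectral data.** We consider polynomials
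$$a(\lambda)=-\frac1{16}\prod_{j=1}^g(1-\lambda/\alpha_j)(1-\bar\alpha_j\lambda),\qquad 0<|\alpha_j|\le1,$$
and put $\nu^2=a/\lambda$. The isospectral set $I(a)$ consists of the traceless matrices $\xi=\sum_{k=-1}^g\xi_k\lambda^k$ that are normal for $|\lambda|=1$ and satisfy $\xi_{-1}\in\left(\begin{smallmatrix}0&i\mathbb R^+\\0&0\end{smallmatrix}\right)$ and $\det\xi=-\nu^2$. Each $\xi\in I(a)$ determines a solution $\omega$ of (2.1).

We call $T\neq0$ a *period* of $a$ if there are holomorphic functions $D,f$ on $\mathbb C^*$ such that, with $\mu=D/2+f\nu$,
$$D^2-4=4f^2\nu^2,\qquad D(\mathbb S^1)\subset[-2,2],\qquad \lim_{\lambda\to0}\mu e^{-T\nu}=1. \tag{2.3}$$
A *datum* $d=(a,T,\nu_*)$ consists of $a$, a period $T$ and a value $\nu_*$ of $\nu$ at $\lambda_*$, subject to the closing conditions
$$f(1)=0,\qquad \mu(\lambda_*,\nu_*)=\sigma e^{(1+i\beta)\Phi}\quad\text{with }\sigma=D(1)/2=\pm1,\ \Phi\in\mathbb R. \tag{2.4}$$
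We call $g$ the *genus* of $d$ and $\Phi$ its *flux*. The *members* of $d$ form the set
$$J(d)=\{(\xi,[v]):\xi\in I(a),\ \xi(\lambda_*)v=\nu_*v\}.$$
Deleting the unimodular roots of $a$ gives a polynomial $\hat a$ of degree $2\hat g$. This does not change the surfaces (2.2).

**Proposition 2.2.** *The set $J(d)$ is compact and connected, and its members are cylinders with period $T$. A CMC torus with a chosen period $T$ is a member of a datum, all of whose members are tori with the same lattice.*

The datum constructed in the proof is the *spectral datum* of the torus, and its genus is the *spectral genus*.

**Section 5. Fillings.** A datum is *filled* if all its members $\mathbb C/T\mathbb Z\to\mathbb S^3_\tau$ have fillings. In the next statement $H\ge0$ may vary.

**Proposition 2.3.**

(i) *Data sufficiently close to a filled datum are filled.*

(ii) *A limit of filled data has a member with a filling.*

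(iii) *If the spectral datum of a torus has a member with a filling, then it is filled. A torus is Alexandrov embedded if and only if its datum is filled for some period $T$.*

**Section 6. The curvature estimate.**

**Theorem 2.4.** *Fix $H>0$, $g$ and $\Phi_0>0$. The filled data of genus $g$ with $|\Phi|\ge\Phi_0$ form a compact set.*

**Section 7. Deformations.**

**Proposition 2.5.** *Let $d$ be a datum with $\hat g\ge1$, and let $m\le g$. For $(H',\Phi')$ near $(H,\Phi)$ with $H'\ge 0$, there is a datum for $H'$ with flux $\pm\Phi'$ and genus between $m$ and $\max(\hat g,m+1)$. Up to unimodular roots, it tends to $d$ as $(H',\Phi')\to(H,\Phi)$.*

**Section 8. Hopf cylinders.** A *Hopf datum* is one with $\hat g=0$ whose period is the meridian of the mean convex side of the Hopf torus. Hopf data are filled by solid cylinders.

**Proposition 2.6.** *A filled datum with $\hat g=0$ is a Hopf datum, and has genus at most two.*

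**Definition 2.7.** For $H>0$ let $\mathcal Z_H$ be the space of data of genus at most two with $\Phi\ne0$, where data differing by unimodular roots are identified. Take the components of all $\mathcal Z_H$ that contain a Hopf datum. The *unduloid data* are the elements of these components, their limits, and the Hopf data. Their members are the *unduloids*.

**Proof of the Main Theorem.** Suppose that a filled datum has genus $g\ge3$. Then $\hat g\ge1$ by Proposition 2.6. By Propositions 2.5 and 2.3(i), there is a filled datum with $H>0$, $\Phi\ne0$ and genus $g$ or $g+1$.

Fix this $H$. By Theorem 2.4, some datum maximizes $|\Phi|$ among the filled data of genus $g$ or $g+1$. It again has $\hat g\ge1$. Proposition 2.5 with $m=g$ and Proposition 2.3(i) produce a larger flux, a contradiction. So filled data have genus at most two, and Proposition 2.3(iii) gives the first assertion.

Next let $d\in\mathcal Z_H$ be filled. The set $K\subset\mathcal Z_H$ of filled data with $|\Phi|\ge|\Phi(d)|$ is a compact Hausdorff space. The same maximization shows that every nonempty open and closed subset of $K$ contains a Hopf datum. There are finitely many Hopf data, so the component of $d$ contains one.

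Any other filled datum is a Hopf datum or, by Proposition 2.5, a limit of such $d$. Hence all filled data are unduloid data.

Conversely, the filled data are open in $\mathcal Z_H$ by Proposition 2.3(i) and closed by Theorem 2.4. So the components in Definition 2.7 consist of filled data. By Proposition 2.3(ii) and (iii), a torus with an unduloid datum is Alexandrov embedded. ∎

## 3. CMC surfaces and the sinh-Gordon equation

Let $V$ be the unit vertical field with $\tau\theta(V)=-1$, and orient $\mathbb S^3_\tau$ so that the bundle curvature is $+\tau$. For a conformal immersion write the metric as $\Lambda|dz|^2$ and the Hopf differential as $p\,dz^2$. Put $u=\langle N,V\rangle$ and $A=\langle V,X_z\rangle$. By [10, Theorem 2.3],
$$A_{\bar z}=\tfrac12cu\Lambda,\qquad u_z=-\bar cA-\frac{2p\bar A}{\Lambda},\qquad 4|A|^2=\Lambda(1-u^2),\qquad A_z-\frac{\Lambda_z}{\Lambda}A=up. \tag{3.1}$$
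These hold also for variable $H$, and $(\Lambda,u,H,p,A)$ determines the immersion up to isometry. If $H$ is constant, the Abresch–Rosenberg differential $Q=2cp-kA^2$, with $k=4-4\tau^2$, is holomorphic [1].

On a torus $Q\ne0$. Otherwise $u_z=-(|c|^2+\frac k4(1-u^2))A/c$, so $A$ vanishes at a maximum of $u$. At each zero of $A$, (3.1) would give $A_z=0\ne A_{\bar z}$. All zeros would then have index $-1$, which is impossible on a torus.

We may therefore normalize $Q=\frac14$. Where $A\ne0$, put $u=\tanh t$. Then $\Lambda=4|A|^2\cosh^2t$, and the first two equations of (3.1) become
$$(\log A)_{\bar z}=c\bar A\sinh2t,\qquad t_z=-\bar cA\Big(\cosh^2t+\frac{(1-r^2)^2}{4r^2}\Big)-\frac1{16cA}. \tag{3.2}$$
Here we used $k/|c|^2=(1-r^2)^2/r^2$.

**The Riccati equation.** Put $\chi=\psi_2/\psi_1$, $S=|\chi|^2$ and $Z=e^\omega\chi$. The equation $d\psi=-\Omega_{\lambda_*}\psi$ induces on the line $[\psi]$ the system
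$$(\log Z)_{\bar z}=\frac i4\Big(\frac S{\bar Z}-\frac{\lambda_*\bar Z}S\Big),\qquad(\log S)_z=\frac i4\Big(\frac{(S+r^4)Z}{\lambda_*S}-\frac{1+S}Z\Big). \tag{3.3}$$
Make the substitution
$$S=r^2e^{2t},\qquad A=\frac{A_0Z}{1+S},\qquad A_0=-\frac{i|1-s^2|}{4s}. \tag{3.4}$$
We have $(1+S)(S+r^4)/S=(1-r^2)^2+4r^2\cosh^2t$. Thus the second equation of (3.3) becomes the second equation of (3.2). Given this, the first equation of (3.3) reads
$$(\log A)_{\bar z}=\frac{i\bar Z(S^2-r^4)}{4\bar\lambda_*S(1+S)}=c\bar A\sinh2t.$$
So (3.2) and (3.3) are equivalent. Moreover
$$\sqrt\Lambda=\frac{|1-s^2|}4\,e^\omega\,\frac{1+r^{-2}S}{1+S}. \tag{3.5}$$

**Proof of Proposition 2.1.** Put $P=\frac i4(1-\lambda_*^{-1})$ and $P'=\frac i4(1-\lambda_*)$, so that $P\bar P'=A_0^2$. From $d\Psi=F_1(\Omega_1-\Omega_{\lambda_*})\psi$ and $F_1\in\mathrm{SU}_2$ we get
$$\vartheta:=\frac{\bar\Psi^td\Psi}{|\Psi|^2}=\frac{PZ\,dz+P'\bar Z\,d\bar z}{1+S},\qquad\frac{\det(\Psi,d\Psi)}{|\Psi|^2}=e^\omega\,\frac{-P\psi_2^2\,dz+P'\psi_1^2\,d\bar z}{|\psi|^2}.$$
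The second form equals $X^*\eta$ up to a phase, and $X^*\theta=\operatorname{Im}((1-i\beta)\vartheta)$. Since $1+i\beta=i(s^{-1}-s)/((r^{-1}+r)\sin\varphi)$, we find
$$\frac{\tau}{2i}\big((1-i\beta)P-(1+i\beta)\bar P'\big)=-A_0.$$
Hence $\langle V,X_z\rangle$ is the function $A$ of (3.4). The identity $P\bar P'=A_0^2$ shows that $X$ is conformal, with metric (3.5). The gradient bound follows from $d\log|\Psi|=\operatorname{Re}\vartheta$.

Now compare (3.1) with (3.2). The imaginary part of the equation for $A_{\bar z}$ gives $u=\tanh t$. Its real part shows that the mean curvature is $H$ where $t\ne0$. At any given point $t\neq0$ for generic $v$, so by continuity the mean curvature is $H$ everywhere. The equation for $u_z$ then gives $Q=\frac14$.

Conversely, on a CMC torus (3.4) and (3.5) define smooth doubly periodic maps $\omega$ and $\chi$, the latter with values in $\mathbb{CP}^1$. The set $\{A\ne0\}$ is dense by (3.1), so the line $[1:\chi]$ is parallel for $d+\Omega_{\lambda_*}$. The curvature of this connection is a constant diagonal matrix times the left side of (2.1). It preserves the line, so (2.1) holds. The torus and (2.2) have the same fundamental data and are congruent. ∎

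## 4. Isospectral sets and spectral data

We use the following facts from finite type theory [11, 18]. Our normalization differs from [11] by a rotation of $z$ and a constant diagonal gauge.

- For $\xi\in I(a)$ the unitary factor in the Iwasawa decomposition $\exp(z\xi)=F(z)B(z)$ is the frame of a solution $\omega$. The Killing field $\zeta=F^{-1}\xi F$ takes values in $I(a)$, solves $d\zeta=[\zeta,\Omega]$, and has $\zeta^{12}_{-1}=\frac i4e^\omega$.
- A doubly periodic $\omega$ has a doubly periodic Killing field without zeros in $\mathbb C^*$.
- The set $I(a)$ is compact. It is a torus if $a$ has simple roots.

On $\mathbb S^1$ the operator norm of $\xi$ is $|a|^{1/2}$. In particular $\xi$ vanishes at unimodular roots, which can therefore be divided out.

**Lemma 4.1.** *If $a_n\to a$ in fixed degree, then $I(a_n)\to I(a)$ in the Hausdorff sense. Every $I(a)$ is connected.*

*Proof.* By the norm bound, elements of $I(a_n)$ accumulate on $I(a)$.

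Conversely, let $\xi\in I(a)$. On $\mathbb S^1$ write
$$\xi=c_0\lambda^{(g-1)/2}\begin{pmatrix}R&E\\\bar E&-R\end{pmatrix},\qquad |c_0|=1,\quad R\text{ real},\quad R^2+|E|^2=|a|.$$
Let $\alpha_{j,n}\to\alpha_j$ be the roots of $a_n$. Each unimodular $\alpha_j$ is a root of $R$. Move this root to $\alpha_{j,n}/|\alpha_{j,n}|$, and use
$$|\lambda-\alpha|^2\ge|\alpha|\,\big|\lambda-\alpha/|\alpha|\big|^2\qquad(|\lambda|=1).$$
After multiplying by a factor $1-o(1)$ we obtain real trigonometric polynomials $R_n\to R$ with $R_n^2\le|a_n|$. By the Fejér–Riesz theorem $|a_n|-R_n^2=|E_n|^2$, and we can choose the roots of $E_n$ to converge to those of $E$. Adjusting the constant phases gives $\xi_n\in I(a_n)$ with $\xi_n\to\xi$.

Connectedness follows by approximating $a$ by polynomials with simple roots. ∎

**Monodromy.** Assume (2.3), and let $M=D/2+f\xi$ with $\xi\in I(a)$. Then $M$ is unitary on $\mathbb S^1$. The matrix $M^{-1}\exp(T\xi)$ has eigenvalue $\mu^{-1}e^{T\nu}$, so it extends holomorphically to $\lambda=0$ with a unipotent upper triangular value. By uniqueness of the Iwasawa decomposition,
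$$F(T)=D/2+f\xi\qquad\text{for all }\xi\in I(a). \tag{4.1}$$

Conversely, (4.1) for one $\xi$ implies (2.3), because $B(T)$ then commutes with $\xi$. Such a formula holds whenever $\zeta$ has period $T$ and no zeros. It also passes to limits, so a limit of data with $T\neq 0$ is a datum.

If $F_{\lambda_*}(T)v=\mu_*v$, then
$$X(z+T)=\mu_*^{-1}|\mu_*|^{1+i\beta}F_1(T)X(z).$$
So $X$ has period $T$ exactly when $F_1(T)=\sigma=\pm1$ and $\mu_*=\sigma e^{(1+i\beta)\Phi}$. In that case $\log|\Psi|$ changes by $-\Phi$ along $T$. By Proposition 2.1,
$$|\Phi|\le C\operatorname{length}(\gamma)\quad\text{for every noncontractible loop }\gamma\subset\mathbb C/T\mathbb Z. \tag{4.2}$$

**Proof of Proposition 2.2.** The projection $J(d)\to I(a)$ is onto, and its fibres are points or projective lines. So $J(d)$ is compact and connected. Its members have period $T$ by (4.1) and (2.4).

For a torus take the Killing field without zeros. Every period of the torus satisfies (2.3), with $f(1)=0$. If $v$ is an eigenvector of $\xi(\lambda_*)$, this defines the datum.

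If not, then $f(\lambda_*)=0$ for every period, since $F_{\lambda_*}(T)$ preserves $[v]$. In this case we multiply $\xi$ by $(1-\lambda/\lambda_*)(1-\bar\lambda_*\lambda)$ and divide $f$ by it.

In both cases (2.4) holds for all periods of the torus. By (4.1), these are periods of every member. ∎

## 5. Alexandrov embedded cylinders

Call a family of immersions (2.2) *bounded* if $H$ and $|\omega|$ are uniformly bounded. Such surfaces have bounded geometry. For $x\in\partial W$, let $\varrho(x)$ be the distance from $x$ to its cut point along the inner normal geodesic.

**Lemma 5.1.** *Let $W$ be a complete connected manifold with a local isometry to $\mathbb S^3_\tau$. Suppose that its boundary components belong to a bounded family, with $N$ pointing inwards. The following hold, with constants depending only on the family.*

(a) *We have $\delta\le\varrho\le R$.*

(b) *The boundary is connected. Boundary points at bounded distance in $W$ are at bounded distance in $\partial W$.*

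(c) *The boundary has no other filling.*

(d) *The boundary is not the plane $\mathbb C$. If it is $\mathbb C/T\mathbb Z$, then $y=\operatorname{Im}(z/T)$ extends to a proper smooth function on $W$, which differs by a bounded amount from its value at a nearest boundary point.*

*Proof.* (a) The upper bound follows from $\operatorname{Ric}>0$ and $H\ge0$.

If $\varrho(x_n)\to0$, two boundary sheets face each other at a distance tending to zero. By the maximum principle their limits coincide and are minimal. The gap between the sheets is a positive function on larger and larger balls of the universal cover. By Harnack's inequality it converges, after normalization, to a positive supersolution of the Jacobi equation. The limit surface is then complete, two-sided and stable, which is impossible in positive Ricci curvature [19].

By (a), sequences of such manifolds have pointed limits of the same kind.

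(b) We use Frankel's argument. If there are several components, the infimum of their mutual distances is positive by (a). A limit of almost minimizing paths is a geodesic that locally minimizes the distance between two boundary sheets. The second variations along two parallel orthonormal fields add up to at most $-\int\operatorname{Ric}<0$, a contradiction. If the second assertion failed, a limit would have disconnected boundary.

(c) Let $W'$ be another filling. In the fibre product $W\times_{\mathbb S^3_\tau}W'$, consider the region that contains the common collar. Any of its boundary points outside the common boundary $\Sigma$ lies on a mean convex sheet of $\partial W$ or $\partial W'$, at distance at least $\delta$ from $\Sigma$. The argument of (b), applied to the distance from $\Sigma$ to these points, shows that there are none. The region therefore covers both $W$ and $W'$. It has one sheet over $\Sigma$, so both coverings are isometries.

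(d) Average the coordinates of nearest boundary points with a partition of unity. By (a) and (b) this gives the extension of $y$. For a plane it gives a proper smooth retraction $W\to\mathbb C$. A regular fibre would be a compact one-manifold with exactly one boundary point. ∎

Thus in a bounded family the property of having a filling is closed. The periods of filled cylinders in such a family are bounded, since otherwise a limit would be a plane. Also, a uniformly $C^2$-small normal graph over a surface with a filling has a filling: add an outer collar and cut along the graph.

**Proof of Proposition 2.3.** Part (ii) is the closedness just noted.

(iii) The members of a torus datum are tori with the same lattice, so nearby members are uniformly close. Having a filling is therefore open and closed in the connected set $J(d)$.

Let $W$ be a compact filling of a torus. Its universal cover has connected boundary by Lemma 5.1(b), so $\pi_1(\partial W)\to\pi_1(W)$ is onto. The kernel on first homology has rank one. Hence the universal cover fills a cylinder $\mathbb C/T\mathbb Z$.

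Conversely, if such a cylinder has a filling, Lemma 5.1(c) extends the deck transformations to it. They commute with the map to $\mathbb S^3_\tau$, so they act freely and discontinuously. The quotient is compact by Lemma 5.1(a).

(i) Let $d_n\to d$ with $d$ filled, and let $X_n$ be a member of $d_n$. The sets $J(d_n)$ are invariant under translation of $z$ and accumulate on $J(d)$. So there are $L_n\to\infty$ such that each piece $|y-y_0|\le2L_n$ of $X_n$ is uniformly close to an isometric image of a member of $d$.

Perturb that member to agree with $X_n$ on $|y-y_0|\le L_n$. Let $W_n(y_0)$ be the resulting filling.

Fix $R_1$. We claim that for large $n$ and $|y_0-y_1|\le R_1$, the $R_1$-neighbourhoods of the circle $y=y_0$ in $W_n(y_0)$ and $W_n(y_1)$ are isometric, by a map that is the identity on the boundary. Along a sequence of counterexamples, both manifolds would converge to fillings of the same cylinder. These agree by Lemma 5.1(c). Local inverses of the maps to $\mathbb S^3_\tau$ then give the isometry for large $n$. This proves the claim.

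Choose $K$ large compared with the constants of Lemma 5.1, and then $R_1$ large compared with $K$. In $W_n(jK)$ take a regular level surface $S_j$ of $y$ near the level $jK$. The claim transfers $S_{j+1}$ to $W_n(jK)$, where it bounds a compact region together with $S_j$. Gluing these regions for $j\in\mathbb Z$ gives a filling of $X_n$. ∎

## 6. The curvature estimate

Here $H>0$ is fixed. The first lemma is a variant of the inequalities for the inscribed radius in [3, 6].

**Lemma 6.1.** *Let $W$ be a filling. Suppose that the second fundamental form and its derivative are bounded by $C_0$ near $x\in\partial W$. There are $\delta_0,C>0$, depending only on $C_0,H,\tau$, with the following property. If $\varrho(x)<\delta_0$, there is a smooth function $\phi\ge\varrho$ near $x$ such that, at $x$,*
$$\phi=\varrho,\qquad\Delta\phi\le-H+C|\nabla\phi|^2.$$

*Proof.* Write $\varrho=\varrho(x)$. The cut point $q$ is not focal for $x$, so a second minimizing geodesic reaches it from some $x'\neq x$. Let $e\ne e'$ be the directions of the two geodesics at $q$, and put $m=\langle e,e'\rangle$.

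Take a surface tangent to $\partial W$ at $x'$ and lying outside $W$, whose principal curvatures $\kappa_j$ are those of $\partial W$ lowered by $\varrho$. The distance $b$ from this surface is smooth near $q$ and dominates the distance from $\partial W$.

In Fermi coordinates $(x_1,x_2,t)$ based on normal coordinates at $x$, define $\phi$ by $b(\cdot,\phi)=\phi$. Then $\phi$ dominates the cut distance, with equality at $x$.

Put $v_i=\partial_i+\phi_i\partial_t$. Differentiating once gives $\langle e',\partial_i\rangle=(1-m)\phi_i$. Hence $(1-m)^{-1}\le C(1+|\nabla\phi|^2)$. Differentiating twice gives
$$(1-m)\Delta\phi\le\sum_i\nabla^2b(v_i,v_i)+2Hm+C\varrho+C(1-m)|\nabla\phi|^2. \tag{6.1}$$

The $v_i$ are orthogonal to $e-e'$. So their projections to $e'^\perp$ have the same Gram matrix as their projections to $e^\perp$, namely $1+O(\varrho)$. Since the sectional curvature is positive, Riccati comparison gives $-\nabla^2b\ge\operatorname{diag}(k_j)$ on $e'^\perp$, where $k_j=\kappa_j/(1-\varrho\kappa_j)$. For small $\varrho$,
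$$k_j-\kappa_j=\frac{\varrho k_j^2}{1+\varrho k_j}\ge C\varrho|k_j|-C'\varrho.$$
Therefore $\sum\nabla^2b(v_i,v_i)\le-2H+C\varrho$. Now (6.1) gives
$$\Delta\phi\le-2H+C\varrho(1+|\nabla\phi|^2)+C|\nabla\phi|^2,$$
which proves the lemma. ∎

**Proof of Theorem 2.4.** Let $d_n$ be a sequence of such data, and put $\varepsilon=\varepsilon_n=\prod_j|\alpha_j|^{1/2}$.

Suppose first that $\varepsilon$ stays away from zero. The members then form a bounded family. So $T$ is bounded by Lemma 5.1, and bounded away from zero by (4.2). A subsequence converges to a datum $d$.

Since $\Phi\ne0$, we have $a(\lambda_*)\ne0$, so the eigenline depends continuously on $\xi$. By Lemma 4.1 every member of $d$ is a limit of members of $d_n$. Hence $d$ is filled. It remains to exclude $\varepsilon\to0$.

**Rescaling.** On $\mathbb S^1$ we have $|a|\le C\varepsilon^{-2}$, so all coefficients of $\zeta$ are $O(1/\varepsilon)$. The lowest terms of the Lax equation give $\zeta_0^{11}=\omega_z$ and $\zeta_0^{21}=\frac i4e^{-\omega}$. Thus $e^{\pm\omega}$ and $\omega_z$ are $O(1/\varepsilon)$, and each further derivative costs a factor $1/\varepsilon$.

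Let $a_1$ be the coefficient of $\lambda$ in $a$. The next terms of the Lax equation and of $\det\zeta$ give
$$\omega_z^2-\omega_{zz}=a_1-\tfrac i2e^{-\omega}\zeta_0^{12},\qquad\omega_z^2+\omega_{zz}=a_1-\tfrac i2e^{\omega}\zeta_1^{21}. \tag{6.2}$$
After passing to a subsequence, $\varepsilon^2a_1\to S_0\in\mathbb C$.

The set $I(a)$ contains off-diagonal matrices with $e^{\omega(0)}=\varepsilon$ and with $e^{\omega(0)}=1/\varepsilon$. To get them, let $\xi^{12}$ vanish at all the $\alpha_j$, or at all the $1/\bar\alpha_j$.

For either choice put $w=z/\varepsilon$ and $h=\log\varepsilon\mp\omega$, with the sign chosen so that $h(0)=0$. By (2.1) and (6.2), a subsequence converges smoothly on compact sets to a solution of
$$\Delta h+\tfrac14e^{2h}=0,\qquad h_w^2-h_{ww}=S_0.$$
By Liouville's formula $e^h=4|G'|/(1+|G|^2)$, where $G$ has Schwarzian derivative $-2S_0$.

**Case 1: $S_0=0$.** Take $e^{\omega(0)}=\varepsilon$ and dilate the ambient space by $\varepsilon^{-2}$. By (3.5) and $Q=\frac14$, the dilated cylinders have uniformly bounded curvature.

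Here $G$ is a Möbius map. So the limit is a minimal plane in $\mathbb R^3$ with constant Hopf differential and metric comparable to $(1+|w|^2)^2|dw|^2$. Its Gauss map has degree one, and it is Enneper's surface.

As in Lemma 5.1(a), the fillings can collapse only along stable sheets, and Enneper's surface is unstable. We obtain a complete flat manifold $W$ with minimal boundary, having Enneper's surface as a boundary component.

A complete three-manifold with $\operatorname{Ric}\ge0$, bounded curvature and disconnected minimal boundary is a product [2, Theorem 3]; see also [8, Corollary 1.7]. So $W$ has no other boundary.

Let the limiting inner normal at the end point upwards. An upward ray can leave $W$ only where the inner normal does not point upwards, and such points lie over a fixed disc. So the upward rays from boundary points over a large circle stay in $W$.

The end covers this circle three times. Follow it once around, from $x_0$ to $x_1\ne x_0$. At a large height, the horizontal disc bounded by the circle misses Enneper's surface, so $W$ covers it trivially. Hence the rays from $x_0$ and $x_1$ reach the same point of $W$. One of them then passes through the initial point of the other, which is absurd.

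**Case 2: $S_0\ne0$.** Take $e^{\omega(0)}=1/\varepsilon$ and do not dilate. In the limit the terms $e^{-\omega}$ disappear from $\Omega_\lambda$. Up to a diagonal unitary gauge, what remains is the pullback by $G$ of a family of flat connections on the Riemann sphere. Formula (2.2) is gauge invariant. So the cylinders converge on compact sets of the $w$-plane to $Y\circ G$, where $Y$ is an immersed sphere.

Now $G$ is a Möbius transform of an exponential, and it omits some value $q$. Over a punctured disc $U\setminus\{q\}$ it is the universal covering by a half-plane, with deck translation $w\mapsto w+\Pi$. Let $w'$ be an affine coordinate in which this half-plane is $\operatorname{Re}w'>0$.

On each compact set, Lemma 6.1 applies for large $n$, with constants depending only on $Y$. So $u_n=1-e^{-C\varrho_n}$ satisfies $\Delta u_n\le-c_1$ in the barrier sense wherever $u_n<c_2$, with fixed $c_1,c_2>0$.

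Choose a smooth function $\phi_0$ on $\bar U$ that vanishes on $\partial U$, with $0<\phi_0<c_2$ and $\Delta\phi_0>-c_1/2$ in $U$. For $\delta>0$ the function
$$\phi_0\circ G-\delta\operatorname{Re}\sqrt{1+w'}$$
is negative outside a compact subset of the half-plane, and its second term is harmonic. By the minimum principle it lies below $u_n$ for large $n$.

Letting $\delta\to0$, we find $c_0>0$ and a smaller disc $U'\ni q$ such that
$$\liminf\varrho_n\ge2c_0\quad\text{locally uniformly over }U'\setminus\{q\}.$$
We take $c_0$ less than the injectivity radius of $\mathbb S^3_\tau$.

Lift a circle of small radius $l$ about $q$ to a path from $w_0$ to $w_0+\Pi$. For large $n$, the balls of radius $c_0$ tangent to the boundary along this path lie in the filling $W_n$, and they map isometrically to $\mathbb S^3_\tau$. If $l$ is small, all their images contain the point at distance $c_0$ along the normal at $Y(q)$. By continuity the balls contain one and the same preimage of this point.

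The centres of the first and last balls have images at distance $o(1)$. They are therefore at distance $o(1)$ in $W_n$. Since they lie well inside the cut locus, their feet $w_0$ and $w_0+\Pi$ are at distance $o(1)$ on the cylinder.

As $\Pi\neq0$, we obtain a noncontractible loop of length at most $Cl+o(1)$. For small $l$ this contradicts (4.2) and $|\Phi|\ge\Phi_0$. ∎

## 7. Deformation of spectral data

**Proof of Proposition 2.5.** We first deform $\hat a$, and in this part of the proof $\nu$ and $f$ refer to $\hat a$. Write
$$d\log\mu=\frac{b\,d\lambda}{\nu\lambda^2},$$
where $b$ is a polynomial of degree $\hat g+1$.

It suffices to find deformations that keep $f(1)=0$, and in which $D(\lambda')$ takes any prescribed value near $D(\lambda_*)$, for any $\lambda'$ near $\lambda_*$. Indeed, let $\lambda',\beta'$ be the parameters belonging to $H'$. The equation
$$D(\lambda')=2\sigma\cosh((1+i\beta')\Phi')$$
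gives (2.4) with flux $\pm\Phi'$.

**Flow without common roots of $\hat a$ and $b$.** Let $e$ be a polynomial of degree at most $\hat g+1$ such that $e/(\nu\lambda)$ is imaginary on $\mathbb S^1$. The Whitham equation $\partial_t\log\mu=e/(\nu\lambda)$ reads
$$2\hat a\dot b-b\dot{\hat a}=2\lambda\hat ae'-\hat ae-\lambda\hat a'e.$$
Since $\hat a$ and $b$ are coprime, it defines a smooth flow with $\hat a(0)$ fixed, and this flow preserves (2.3) [12, Section 9]. If $e(1)=0$, it also preserves $f(1)=0$.

As $\hat g\ge1$, we may take
$$e=c_0(\lambda-1)(x+\bar x\lambda^{\hat g}),\qquad x\in\mathbb C,$$
with a suitable unimodular constant $c_0$. Since $|\lambda_*|<1$, the real linear map $x\mapsto e(\lambda_*)$ is invertible.

If $\hat a(\lambda_*)\ne0$, the value of $\log\mu$ over $\lambda_*$ therefore moves freely. If $\hat a(\lambda_*)=0$, then $f(\lambda_*)\ne0$ by coprimality, and we use $\partial_tD=2fe/\lambda$. In both cases the implicit function theorem gives the required deformations.

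**Surgery at a common root.** Otherwise $\hat a$ has a root $\gamma$ with $|\gamma|<1$ near which $D=\pm2+z^n$, for some local coordinate $z$ and some $n\ge2$. Remove a small disc about $\gamma$, and glue in a disc with coordinate $w$ by
$$z^n=(w-t)^{n-1}(w+(n-1)t),\qquad\text{that is,}\qquad z=w-\frac{(n-1)t^2}{2w}+O(t^3).$$
Here $t\in\mathbb C$ is small. Extend $D$ by this polynomial, and do the reflected surgery at $1/\bar\gamma$. Uniformize the new sphere, fixing $0,1,\infty$. This gives a function $D_t$.

If $\hat a$ has order $j$ at $\gamma$, let the new polynomial have a root of order $j-1$ at $w=t$ and a simple root at $w=-(n-1)t$. Treat $1/\bar\gamma$ symmetrically and keep the other roots. Then (2.3) holds with a nearby period, and $f(1)=0$ persists.

This is a Schiffer variation. Away from the discs it changes the coordinate $\lambda$ by
$$\frac{\lambda(\lambda-1)(x+\bar x\lambda)}{(\lambda-\gamma)(1-\bar\gamma\lambda)}+O(t^3),$$
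where $x$ is an invertible real linear function of $t^2$.

If $\lambda_*\ne\gamma$, the displacement of $\lambda_*$ thus has local degree $\pm2$ as a function of $t$. If $\lambda_*=\gamma$, this point has coordinate $w=O(t^2)$, and
$$D_t(\lambda_*)-D(\lambda_*)=(-1)^{n-1}(n-1)t^n+O(t^{n+1}).$$
In both cases $t\mapsto D_t(\lambda_*)$ has nonzero local degree. The degree is stable when $\lambda_*$ is replaced by a nearby $\lambda'$, and this gives the required deformations.

**Restoring the unimodular roots.** Before the deformation, $f/(\lambda-1)$ has at least $g-\hat g$ unimodular roots, counted with multiplicity. Afterwards it has as many nearby roots. Each is unimodular or belongs to a pair $\alpha,1/\bar\alpha$.

Adjoin them to the deformed polynomial as double roots, one root or one pair at a time, until the genus is at least $m$. This preserves (2.3) and (2.4). The resulting genus is at most $\max(\hat g,m+1)$. ∎

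## 8. Hopf cylinders

**Proof of Proposition 2.6.** If $\hat g=0$, then $\omega=0$ and $\chi^2=\lambda_*$, so $u=0$. The surface covers the Hopf torus over a circle of radius $R/2$, where $\cot R=H$ and $0<R\le\pi/2$.

The normal exponential map of the Hopf torus is injective up to distance $R/2$, where it reaches the central fibre. By uniqueness of lifts, the same holds in a filling. A small ball of the filling about a point of this fibre maps isometrically. So the meridian closes up in the filling, and it lies in $T\mathbb Z$. The meridian is primitive in the lattice of the Hopf torus, so it equals $\pm T$.

The meridian has horizontal length $\pi\sin R$. Its vertical length is $2\tau$ times the enclosed area, namely $\pi\tau(1-\cos R)$. By (3.5), $\sqrt\Lambda=\frac12\sin R$. Hence
$$2\pi<|T|=2\pi\sqrt{1+\tau^2\tan^2(R/2)}<4\pi.$$

For $\omega=0$ we have $\log\mu=\frac i4(T\lambda^{-1/2}+\bar T\lambda^{1/2})$. So on $\mathbb S^1$,
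$$D^2-4=-4\sin^2\big(\tfrac12\operatorname{Re}(T\lambda^{-1/2})\big).$$
As $\lambda$ runs once around the circle from a suitable point, the argument of the sine runs once through $[-|T|/2,|T|/2]$. Therefore $D^2-4$ has exactly three unimodular roots, all double.

By (2.3) and $f(1)=0$, the function $D^2-4$ is divisible by $(\lambda-1)^2a$, and all roots of $a$ are unimodular. Hence $g+1\le3$. ∎

**Remark 8.1.** The bound on the genus of filled data is attained. At each of the two double roots other than $\lambda=1$, write $D=\pm(2-z^2)$ with $z$ real on $\mathbb S^1$. The surgery $z^2=w^2+t_j$, with $t_j>0$ small, opens it into two simple roots.

Varying $\operatorname{Im}T$ in the Hopf datum moves $\log\mu(\lambda_*)$ in the direction $s^{-1}-s$, which is perpendicular to $1+i\beta$. So (2.4) can be restored for all small $t_1,t_2$. By Proposition 2.3(i), this gives a two-parameter family of filled data with smooth spectral curves of genus two.

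## References

1. U. Abresch, H. Rosenberg, *Generalized Hopf differentials*, Mat. Contemp. 28 (2005).
2. M. Anderson, L. Rodríguez, *Minimal surfaces and 3-manifolds of non-negative Ricci curvature*, Math. Ann. 284 (1989).
3. B. Andrews, M. Langford, J. McCoy, *Non-collapsing in fully non-linear curvature flows*, Ann. Inst. H. Poincaré Anal. Non Linéaire 30 (2013).
4. B. Andrews, H. Li, *Embedded constant mean curvature tori in the three-sphere*, J. Differential Geom. 99 (2015).
5. A. I. Bobenko, *All constant mean curvature tori in $\mathbb R^3$, $S^3$, $H^3$ in terms of theta-functions*, Math. Ann. 290 (1991).
6. S. Brendle, *Embedded minimal tori in $S^3$ and the Lawson conjecture*, Acta Math. 211 (2013).
7. I. V. Cherednik, *Relativistically invariant quasiclassical limits of integrable two-dimensional quantum models*, Theoret. and Math. Phys. 47 (1981).
8. A. Cucinotta, A. Mondino, *A splitting theorem for manifolds with a convex boundary component and applications*, arXiv:2406.09784.
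9. F. Delduc, M. Magro, B. Vicedo, *Integrable double deformation of the principal chiral model*, Nuclear Phys. B 891 (2015).
10. I. Fernández, P. Mira, *A characterization of constant mean curvature surfaces in homogeneous 3-manifolds*, Differential Geom. Appl. 25 (2007).
11. L. Hauswirth, M. Kilian, M. U. Schmidt, *Finite type minimal annuli in $\mathbb S^2\times\mathbb R$*, arXiv:1210.5606.
12. L. Hauswirth, M. Kilian, M. U. Schmidt, *Properly embedded minimal annuli in $\mathbb S^2\times\mathbb R$*, arXiv preprint (2012).
13. L. Hauswirth, M. Kilian, M. U. Schmidt, *Mean-convex Alexandrov embedded constant mean curvature tori in the 3-sphere*, Proc. London Math. Soc. 112 (2016).
14. L. Hauswirth, M. Kilian, M. U. Schmidt, *On mean-convex Alexandrov embedded surfaces in the 3-sphere*, Math. Z. 281 (2015).
15. C. Klimčík, *On integrability of the Yang–Baxter σ-model*, J. Math. Phys. 50 (2009).
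16. J. Liu, X. Ma, *Embedded constant mean curvature tori in hemispheres of Berger spheres*, arXiv:2609.23484.
17. J. M. Manzano, F. Torralbo, *Horizontal Delaunay surfaces with constant mean curvature in $\mathbb S^2\times\mathbb R$ and $\mathbb H^2\times\mathbb R$*, arXiv:2007.06882.
18. U. Pinkall, I. Sterling, *On the classification of constant mean curvature tori*, Ann. of Math. 130 (1989).
19. R. Schoen, S.-T. Yau, *Complete three-dimensional manifolds with positive Ricci curvature and scalar curvature*, Ann. of Math. Stud. 102 (1982).
20. F. Torralbo, *Rotationally invariant constant mean curvature surfaces in homogeneous 3-manifolds*, Differential Geom. Appl. 28 (2010).
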